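# Ergodic square functions and $H^\infty$-calculus for contractions on $L_p$, without dilations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hong, Liu and Xu proved a square function inequality for the ergodic averages of invertible power bounded operators, and of convex combinations of Lamperti contractions, on noncommutative $L_p$-spaces. We prove it for every contraction on a commutative $L_p$-space, $1<p<\infty$. On noncommutative $L_p$-spaces we prove it for every positive contraction, every 2-contraction and every Dunford–Schwartz operator, and for every contraction when $p$ or $p'$ is even. The same argument gives a bounded $H^\infty$-calculus for every contraction semigroup on a commutative $L_p$-space and for every noncommutative diffusion semigroup.

## 1. Introduction

Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Let $1<p<\infty$ and $p'=p/(p-1)$. For an operator $T$ on $L_p(\mathcal M)$ put $M_n(T)=\frac1{n+1}\sum_{k=0}^nT^k$. We study the inequality
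$$
\big\|\big(M_{n_{i+1}}(T)x-M_{n_i}(T)x\big)_i\big\|_{L_p(\mathcal M;\ell_2^{rc})}\le C\|x\|_p, \tag{1.1}
$$
required for all $x$ and all finite increasing sequences $(n_i)$. By the noncommutative Khintchine inequality, the $L_p(\mathcal M;\ell_2^{rc})$-norm of $(x_i)$ is equivalent to the Rademacher average $\mathbb E\|\sum\varepsilon_ix_i\|_p$. For commutative $\mathcal M$ it is equivalent to $\|(\sum|x_i|^2)^{1/2}\|_p$.

### Previous results

Jones, Ostrovskii and Rosenblatt [JOR] proved (1.1) for all contractions when $p=2$. For commutative $\mathcal M$ it is known for the shift (see [JKRW] and the references in [HLX]). By dilation it follows for contractions dominated by positive contractions.

Hong, Liu and Xu [HLX, Theorems 1.1 and 1.4] proved (1.1) on $L_p(\mathcal M)$ when $\sup_{k\in\mathbb Z}\|T^k\|<\infty$, and when $T$ lies in the strongly closed convex hull of the Lamperti contractions. Hong, Liu, Ray and Xu [HLRX] extended this to groups of polynomial growth and to semigroups with joint dilations; see also [BS].

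For $p\ne2$ these results rest on transference or isometric dilation. Even completely positive contractions can fail to have such a dilation [JL]. Ghorui, Hong and Ray [GHR] recently proved the *maximal* ergodic inequality for all positive contractions without dilation, but they do not treat square functions.

The situation is similar for the $H^\infty$-calculus. On commutative $L_p$-spaces it is bounded for positive contraction semigroups and for symmetric contraction semigroups [Co, HP, CD]. Boundedness for arbitrary contraction semigroups is asked in [Fa, Problem 3]. Boundedness for noncommutative diffusion semigroups is left open in [JMX].

### New results

Call a contraction $T$ on $L_p(\mathcal M)$ **admissible** if at least one of the following holds.

* **(a)** $\mathcal M$ is commutative.
* **(b)** $T$ is positive.
* **(c)** $\mathrm{id}_{\mathbb M_2}\otimes T$ is a contraction on $L_p(\mathbb M_2\otimes\mathcal M)$.
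* **(d)** $p$ or $p'$ is an even integer.
* **(e)** $T$ maps $L_1(\mathcal M)\cap\mathcal M$ into itself, contractively for $\|\cdot\|_1$ and for $\|\cdot\|_\infty$.

In (a) and (d), $T$ is an arbitrary contraction. In (a)–(d) it need only act on one $L_p$-space. No positivity is assumed in (e). A semigroup is admissible if all its members are contractions satisfying the same one of these conditions.

**Theorem A.** *Every admissible contraction satisfies (1.1), with $C$ depending only on $p$.*

Let $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$. Let $H_0^\infty(\Sigma_\theta)$ consist of the holomorphic functions on $\Sigma_\theta$ that are $O(\min(|z|,|z|^{-1})^\epsilon)$ for some $\epsilon>0$.

**Theorem B.** *Let $-A$ generate an admissible $C_0$-semigroup on $L_p(\mathcal M)$, and let $\pi/2<\theta<\pi$. Then*
$$\|f(A)\|\le C_{p,\theta}\sup_{\Sigma_\theta}|f|\qquad(f\in H_0^\infty(\Sigma_\theta)).$$

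Case (a) answers the $H^\infty$-calculus question of [Fa, Problem 3]. Case (e) covers all diffusion semigroups in the sense of [JMX].

Both theorems follow from one estimate for singular integrals. Let $\mathbb G$ be $\{0,1,2,\dots\}$ or $[0,\infty)$. Let $\mathcal A$ be the convolution algebra of finite real measures on $\mathbb G$, with the variation norm and unit $1=\delta_0$. We write convolution as a product. For a semigroup $(T_s)_{s\in\mathbb G}$ put $\mu(T)x=\int T_sx\,d\mu(s)$. Define
$$Z(t)=\{\nu\in\mathcal A:\ \|\nu\|\le1,\ \nu(\mathbb G)=0,\ \operatorname{supp}\nu\subset[0,t]\}.$$
For $0<a\le b$ with $b\in\mathbb G$, an **$(a,b)$-atom** is a measure $\kappa\in Z(b)$ such that $\|(1-\delta_s)\kappa\|\le s/a$ for all $s\in\mathbb G$.

**Theorem C.** *Let $(T_s)_{s\in\mathbb G}$ be a strongly continuous admissible semigroup. Let $\kappa_i$ be finitely many $(a_i,b_i)$-atoms, and suppose that no point lies in more than $R$ of the intervals $[a_i,4b_i]$. Then $\|\sum_i\kappa_i(T)\|\le C_pR$.*

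The cases of (1.1) proved in [HLX] also follow (Remark 5.1). We do not settle the case of an arbitrary contraction on a noncommutative $L_p$-space when neither $p$ nor $p'$ is even. Nor do we address the $R$-analyticity part of [Fa, Problem 3].

### Method and conventions

We show that a convex functional which decreases under the semigroup is comparable to a sum of its second differences over all scales. We then compare two such functionals. Telescoping along successive averages goes back to G. Birkhoff's proof of the mean ergodic theorem. The auxiliary function of two variables is in the spirit of Burkholder's method and of [CD]. The polynomial structure of even exponents is used, in a different way, in [EGH].

We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ for a two-sided estimate. Constants depend only on $p$ (in Section 2, only on $K$) unless a subscript says otherwise.

We use the standard facts about $L_p(\mathcal M)$ found in [PX]: Hölder's and Clarkson's inequalities, duality, interpolation, type $\min(p,2)$, and smoothness of the norm. We also use the continuity of the Mazur maps and the Ando–Kosaki inequality (see [Ri]):
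$$
\|a^\alpha-b^\alpha\|_{2/\alpha}\le\|a-b\|_2^{\alpha}\qquad(a,b\in L_2(\mathcal M)_+,\ 0<\alpha\le1). \tag{1.2}
$$

## 2. An energy estimate for convex functionals

Let $(T_s)_{s\in\mathbb G}$ be a bounded strongly continuous semigroup on a real Banach space $F$. We write $\mu y$ for $\mu(T)y$. Let $\Psi:F\to[0,\infty)$ be convex and $C^1$, with $\Psi(0)=0$. Put
$$
\beta_y(h)=\Psi(y+h)-\Psi(y)-\Psi'(y)h\ \ge 0,\qquad Q_y(h)=\beta_y(h)+\beta_y(-h),\qquad \varrho(y,w)=Q_y(w-y).
$$
Throughout this section we assume, for all $s,y,h$,
$$
\textbf{(H1)}\quad\Psi(T_sy)\le\Psi(y),\qquad\qquad\textbf{(H2)}\quad\beta_y(\pm2h)\le K\beta_y(h).
$$

The function $Q_y$ is continuous, even and convex, and $Q_y(0)=0$. Convexity and (H2) give
$$
\beta_y\le Q_y\lesssim\beta_y,\qquad Q_y(h+h')\lesssim Q_y(h)+Q_y(h'),\qquad Q_y(\lambda h)\lesssim_\lambda Q_y(h). \tag{2.1}
$$
With $e=w-y$ we have $Q_w(h)=\beta_y(e+h)+\beta_y(e-h)-2\beta_y(e)$. Hence
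$$
Q_w(h)\lesssim Q_y(h)+\varrho(y,w). \tag{2.2}
$$
Taking $h=e$ gives $\varrho(w,y)\lesssim\varrho(y,w)$. Moreover,
$$\varrho(y,w')\lesssim Q_w(w'-y)+\varrho(w,y)\lesssim\varrho(y,w)+\varrho(w,w').$$
Repeated bisection of a chain now yields
$$
\varrho(w_0,w_n)\lesssim n^C\sum_{i<n}\varrho(w_i,w_{i+1}). \tag{2.3}
$$

### Dissipation

For a probability measure $\mu\in\mathcal A$ set
$$\bar\mu=\tfrac12(1+\mu),\qquad D_\mu(y)=\Psi'(y)(y-\mu y)=\int D_{\delta_s}(y)\,d\mu(s).$$
By (H1) and Jensen's inequality, $\Psi(\mu y)\le\Psi(y)$. For $0<t\in\mathbb G$, let $U_t$ be the uniform probability measure on $\mathbb G\cap[0,t)$.

**Lemma 2.1.** *For every probability measure $\mu$ and all $y,w,g\in F$:*

1. $Q_y(y-\mu y)\lesssim D_\mu(y)$. *In particular $D_\mu(y)\geq0$.*
2. $\Psi'(y)(g-\mu g)\le D_\mu(y)+Q_y(g)$.
3. $D_\mu(y)\approx\Psi(y)-\Psi(\bar\mu y)$.
4. $D_\mu(w)\lesssim D_\mu(y)+\varrho(y,w)$.
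5. $D_{\delta_s}(y)\lesssim D_{U_{2t}}(y)$ *whenever $s\le t$.*

*Proof.* (1) We have $\beta_y(\mu y-y)=\Psi(\mu y)-\Psi(y)+D_\mu(y)\le D_\mu(y)$. Now use (2.1).

(2) Rearrange the inequalities
$$\Psi(y)+\Psi'(y)\big(\mu(y-g)-y\big)\le\Psi(\mu(y-g))\le\Psi(y-g)=\Psi(y)-\Psi'(y)g+\beta_y(-g).$$

(3) Let $w=\bar\mu y$. Then $\frac12D_\mu(y)=\Psi(y)-\Psi(w)+\beta_y(w-y)$, and
$$0\le\beta_y(w-y)\lesssim\varrho(w,y)=\Psi(y)+\Psi(\mu y)-2\Psi(w)\le2\big(\Psi(y)-\Psi(w)\big).$$

(4) Let $e=w-y$. Bounding $\Psi(\bar\mu w)$ below by the tangent plane at $y$, we get
$$\Psi(w)-\Psi(\bar\mu w)\le\beta_y(e)+\Psi'(y)(w-\bar\mu w)=\beta_y(e)+\tfrac12D_\mu(y)+\tfrac12\Psi'(y)(e-\mu e).$$
Apply (2) and (3).

(5) For probability measures $\mu,\nu$ we have $1-\mu=(1-\mu\nu)-(1-\nu)+(1-\mu)(1-\nu)$. Apply (2) with $g=2(y-\nu y)$ to obtain
$$D_\mu(y)\le D_{\mu\nu}(y)+\tfrac12D_\mu(y)+\tfrac12Q_y(g).$$
By (1), $D_\mu(y)\lesssim D_{\mu\nu}(y)+D_\nu(y)$. Take $\mu=\delta_s$ and $\nu=U_t$. Both $\mu\nu$ and $\nu$ are dominated by $2U_{2t}$, and all $D_{\delta_r}(y)$ are nonnegative. This proves (5). ∎

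### Energy

Fix positive scales $t_0,t_1,\dots$ in $\mathbb G$ with $t_{k+1}\ge4t_k$. Put
$$c_k=U_{2t_k},\qquad S_0=1,\qquad S_{k+1}=\bar c_kS_k.$$
Then $\|(1-\delta_s)c_k\|\le s/t_k$. For $j\le k$, the probability measure $S_{j,k}=\bar c_j\cdots\bar c_{k-1}$ is supported in $[0,t_k]$; empty products equal $1$. Every $\nu\in Z(t)$ satisfies $\nu=\int(\delta_s-1)\,d\nu(s)$, so
$$
\|\nu\mu\|\le\sup_{s\le t}\|(1-\delta_s)\mu\|\qquad(\nu\in Z(t),\ \mu\in\mathcal A). \tag{2.4}
$$

For $k,n\ge0$ and $0<\gamma<1$ define
$$
\mathcal K_{k,n}=\{\nu S_i:\ i\ge0,\ |i-k|\le n,\ \nu\in Z(t_{k+n})\},\qquad
\mathcal B_k(\gamma)=\overline{\operatorname{conv}}\bigcup_{n\ge0}\gamma^n\mathcal K_{k,n}.
$$
The sets $\mathcal B_k(\gamma)\subset\mathcal A$ are symmetric and increase with $\gamma$. The *energy* of $y$ is
$$
\mathcal E_\gamma^\Psi(y)=\sum_{k\ge0}\ \sup_{\omega\in\mathcal B_k(\gamma)}Q_{S_ky}(\omega y).
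$$

**Proposition 2.2.** *For every $y\in F$ we have $\mathcal E^\Psi_\gamma(y)\lesssim_\gamma\Psi(y)$. If $S_ky\to0$, then also $\Psi(y)\lesssim\mathcal E^\Psi_{1/2}(y)$.*

*Proof.* Put $y_k=S_ky$, $e_k=D_{c_k}(y_k)$ and $e_{k,n}=\sum_{i\ge0,\,|i-k|\le n}e_i$. By Lemma 2.1(3) and telescoping,
$$
\sum_ke_k\approx\Psi(y)-\lim_k\Psi(y_k)\le\Psi(y). \tag{2.5}
$$
Lemma 2.1(1) gives $\varrho(y_k,y_{k+1})\lesssim e_k$. By (2.3), $\varrho(y_i,y_j)\lesssim(n+1)^Ce_{k,n}$ whenever $|i-k|\le n$ and $|j-k|\le n$. Lemma 2.1(4) then gives
$$
D_{c_{k+n}}(y_i)\lesssim e_{k+n}+\varrho(y_{k+n},y_i)\lesssim(n+1)^Ce_{k,n}\qquad(|i-k|\le n). \tag{2.6}
$$

*Upper bound.* Let $|i-k|\le n$ and $s\le t_{k+n}$. By (2.2), Lemma 2.1(1), Lemma 2.1(5) and (2.6),
$$Q_{y_k}(T_sy_i-y_i)\lesssim D_{\delta_s}(y_i)+\varrho(y_i,y_k)\lesssim(n+1)^Ce_{k,n}.$$
If $\omega=\nu S_i\in\mathcal K_{k,n}$, then $\omega y=\int(T_sy_i-y_i)\,d\nu(s)$. Jensen's inequality gives the same bound for $Q_{y_k}(\omega y)$. By convexity,
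$$\sup_{\omega\in\mathcal B_k(\gamma)}Q_{y_k}(\omega y)\lesssim\sum_{n\ge0}\gamma^n(n+1)^Ce_{k,n}.$$
Sum over $k$, and use $\sum_ke_{k,n}\le(2n+1)\sum_ke_k$ together with (2.5).

*Lower bound.* For $n\ge1$ let $\nu_{k,n}=(1-c_k)c_{k+1}\cdots c_{k+n-1}$. By (2.4), $\nu_{k,n}\in16\cdot4^{-n}Z(t_{k+n})$. Therefore
$$\omega_{k,n}:=2^{n-4}\nu_{k,n}S_k\in\mathcal B_k(1/2),\qquad 1-c_k=\sum_{n\ge1}(1-c_{k+n})\nu_{k,n},$$
the second formula being a telescoping sum. For $\lambda\ge1$, Lemma 2.1(2) gives
$$
\begin{aligned}
e_k&=\sum_{n\ge1}\frac{2^{4-n}}{\lambda}\,\Psi'(y_k)\big((1-c_{k+n})\lambda\omega_{k,n}y\big)\\
&\le\sum_{n\ge1}\frac{2^{4-n}}{\lambda}\Big(D_{c_{k+n}}(y_k)+Q_{y_k}(\lambda\omega_{k,n}y)\Big).
\end{aligned}
$$
Summing over $k$ and using (2.6) and (2.1), we obtain
$$\sum_ke_k\le\frac{C}{\lambda}\sum_ke_k+C_\lambda\,\mathcal E^\Psi_{1/2}(y),$$
with $C\geq 1$ independent of $\lambda$. The sum $\sum e_k$ is finite, so we may take $\lambda=2C$ and absorb the first term. If $y_k\to0$, then (2.5) gives $\Psi(y)\lesssim\sum e_k$, which finishes the proof. ∎

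### Lacunary sums

A **lacunary sum** for the scales $(t_k)$ is a finite sum $m=\sum_{j=0}^N\kappa_j$ such that
$$\kappa_j\in Z(t_j)\quad(j\ge0),\qquad\|(1-\delta_s)\kappa_j\|\le s/t_{j-1}\quad(j\ge1,\ s\in\mathbb G).$$

**Lemma 2.3.** *Let $m$ be a lacunary sum. Then $\|S_km\|\to0$. If $\frac12\le\gamma<\gamma'<1$, then $m\,\mathcal B_k(\gamma)\subset C_{\gamma,\gamma'}\,\mathcal B_k(\gamma')$ for all $k$.*

*Proof.* For $i\ge j$, (2.4) gives $\|c_i\kappa_j\|\le4^{j-i}$. Hence
$$\|S_{j,i+1}\kappa_j\|\le\tfrac12\|S_{j,i}\kappa_j\|+\tfrac12\,4^{j-i}.$$
By induction,
$$
\|S_{j,i}\kappa_j\|\le3\cdot2^{j-i}-2\cdot4^{j-i}\le3\cdot2^{j-i}. \tag{2.7}
$$
This proves the first assertion.

Let $\omega=\nu S_i\in\mathcal K_{k,n}$ and put $n_j=\max(n,|j-k|)$. We claim that
$$\omega\kappa_j\in4\cdot2^{\,n-n_j}\,\mathcal K_{k,n_j+1}.$$
There are three cases.

* If $|j-k|\le n$, then $\nu\kappa_j\in Z(t_{k+n+1})$.
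* If $j>k+n$, then $\nu\kappa_j$ has total mass zero and is supported in $[0,t_{j+1}]=[0,t_{k+n_j+1}]$. By (2.4), its norm is at most $t_{k+n}/t_{j-1}\le4\cdot4^{n-n_j}$.
* If $j<k-n$, then $j<i$ and $\omega\kappa_j=(\nu S_{j,i}\kappa_j)S_j$. The measure in brackets has total mass zero and is supported in $[0,3t_{k+n}]$. By (2.7), its norm is at most $3\cdot2^{j-i}\le3\cdot2^{n-n_j}$.

This proves the claim. Summing over $j$ gives $\gamma^n\omega m\in C_n\mathcal B_k(\gamma')$, where
$$
C_n=\frac4{\gamma'}\Big(\frac{\gamma}{\gamma'}\Big)^n\sum_j(2\gamma')^{n-n_j}\le\frac4{\gamma'}\Big(\frac{\gamma}{\gamma'}\Big)^n\Big(2n+1+\frac2{2\gamma'-1}\Big).
$$
This is bounded in $n$. Passing to closed convex hulls completes the proof. ∎

## 3. Two functionals on $L_p$

In this section $2\le p<\infty$ and $\mathcal N$ is a semifinite von Neumann algebra. Let $\Phi(y)=\|y\|_p^p$ on the self-adjoint part $L_p(\mathcal N)_{sa}$. A superscript on $\beta$ or $Q$ indicates the functional used. We use the convention $|y|^0=1$.

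**Lemma 3.1.** *For $y,h\in L_p(\mathcal N)_{sa}$,*
$$\beta^\Phi_y(h)\approx\big\||y|^{p/2-1}h\big\|_2^2+\|h\|_p^p.$$
*In particular, $\Phi$ satisfies (H2) with $K$ depending only on $p$.*

*Proof.* The case $p=2$ is trivial, so let $p>2$. Put $w=y+h$ and $\beta=\beta^\Phi_y(h)$. By continuity we may assume that $y=\sum r_if_i$ and $w=\sum s_jg_j$ are finite spectral decompositions, where $\sum f_i=\sum g_j$ is a projection of finite trace.

For real $r,s$, Taylor's formula gives
$$|s|^p-|r|^p-p|r|^{p-2}r(s-r)\approx(|r|^{p-2}+|s|^{p-2})(s-r)^2\gtrsim(|s|^{p/2}-|r|^{p/2})^2.$$
Sum this over the pairs $(r_i,s_j)$ with the nonnegative weights $\tau(f_ig_j)$. Expanding the squares and using the trace property, we obtain
$$
\beta\approx\big\||y|^{p/2-1}h\big\|_2^2+\big\||w|^{p/2-1}h\big\|_2^2,\qquad\big\||w|^{p/2}-|y|^{p/2}\big\|_2^2\lesssim\beta. \tag{3.1}
$$
Clarkson's inequality $\Phi(y+\frac h2)+\Phi(\frac h2)\le\frac12(\Phi(y)+\Phi(w))$ gives $\Phi(h/2)\le\beta/2$. With (3.1), this proves the lower bound for $\beta$.

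For the upper bound, apply (1.2) with $\alpha=1-2/p$ to $|w|^{p/2}$ and $|y|^{p/2}$. By Hölder's inequality and (3.1),
$$\big\|(|w|^{p/2-1}-|y|^{p/2-1})h\big\|_2^2\lesssim\beta^{1-2/p}\|h\|_p^2.$$
Hence $\beta\lesssim\||y|^{p/2-1}h\|_2^2+\beta^{1-2/p}\|h\|_p^2$. Young's inequality finishes the proof. ∎

Write $p/2-1=d+\sigma$, with an integer $d\ge0$ and $0\le\sigma<1$. Thus $\sigma=0$ exactly when $p$ is even. Let $\Theta=\{0\}$ if $\sigma=0$, and $\Theta=\{1,\dots,d+1\}$ otherwise. For $L\ge1$ and $v,u\in L_p(\mathcal N)_{sa}$ define
$$
\Psi_L(v,u)=\sum_{\theta\in\Theta}\ \sum_{j=0}^{d+1}\big\|\theta v^2+(v+jLu)^2\big\|_{p/2}^{p/2}.
$$
Clearly
$$
\Psi_L(v,u)\lesssim\|v\|_p^p+L^p\|u\|_p^p. \tag{3.2}
$$

**Lemma 3.2.** *The functional $\Psi_L$ is convex and $C^1$, and it satisfies (H2) with $K$ depending only on $p$. For all $v,u,h_0,\dots,h_{d+1}\in L_p(\mathcal N)_{sa}$,*
$$
Q_v^\Phi(h_0)\lesssim L^{-2}\sum_{i=1}^{d+1}Q^{\Psi_L}_{(v,u)}(h_i,h_{i-1}).
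$$

*Proof.* For self-adjoint $a,b$ let
$$\iota(a,b)=\begin{pmatrix}0&a&b\\a&0&0\\b&0&0\end{pmatrix}\in L_p(\mathbb M_3\otimes\mathcal N)_{sa}.$$
Then $\Phi(\iota(a,b))=2\|a^2+b^2\|_{p/2}^{p/2}$. So $\Psi_L$ is a sum of compositions of $\frac12\Phi$ with linear maps. The first assertion follows from Lemma 3.1.

Fix self-adjoint $h',h$ and put $q=Q^{\Psi_L}_{(v,u)}(h',h)$. Let $\lambda\in\{0,L,\dots,(d+1)L\}$ and $\theta\in\Theta$. Put
$$w=v+\lambda u,\qquad g=h'+\lambda h,\qquad Y=\iota(\sqrt\theta\,v,w),\qquad H=\iota(\sqrt\theta\,h',g).$$
Each summand of $\Psi_L$ contributes a nonnegative amount to $q$. So Lemma 3.1 gives
$$
\big\||Y|^\sigma Y^dH\big\|_2^2+\|g\|_p^p\lesssim q. \tag{3.3}
$$
Comparing $\lambda=0$ with $\lambda=L$, we get
$$
\|h\|_p^p\lesssim L^{-p}q. \tag{3.4}
$$

The matrix $Y^2$ is block diagonal, with upper left entry $W=\theta v^2+w^2$. Define
$$
G(\theta)=\begin{cases}W^{d/2}g,&d\text{ even},\\[2pt] W^{(d-1)/2}(\theta vh'+wg),&d\text{ odd}.\end{cases}
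$$
Then $W^{\sigma/2}G(\theta)$ is an entry of $|Y|^\sigma Y^dH$: the $(1,3)$ entry for even $d$, and the $(1,1)$ entry for odd $d$. By (3.3), $\|W^{\sigma/2}G(\theta)\|_2^2\lesssim q$ for $\theta\in\Theta$. Also, $G$ is a polynomial in $\theta$ of degree at most $d$, and $G(0)=w^dg$. We claim that
$$
\big\||v|^\sigma(v+\lambda u)^d(h'+\lambda h)\big\|_2^2\lesssim q. \tag{3.5}
$$
If $\sigma=0$, this is the estimate just obtained at $\theta=0$. If $\sigma>0$, then $W\ge v^2$ for $\theta\in\Theta$, so $W^\sigma\ge|v|^{2\sigma}$ by operator monotonicity. Thus $\||v|^\sigma G(\theta)\|_2^2\lesssim q$ for $\theta=1,\dots,d+1$. Lagrange interpolation gives the same bound at $\theta=0$, which is (3.5).

Write $|v|^\sigma(v+\lambda u)^d=\sum_{i=0}^dP_i\lambda^i$, and put $P_{d+1}=0$. The expression inside the norm in (3.5) is an $L_2$-valued polynomial in $\lambda$ of degree at most $d+1$. For $i\ge1$, its coefficient of $\lambda^i$ is $P_ih'+P_{i-1}h$. Since (3.5) holds at $\lambda=0,L,\dots,(d+1)L$, Lagrange interpolation gives
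$$
\|P_ih'+P_{i-1}h\|_2^2\lesssim L^{-2i}\,Q^{\Psi_L}_{(v,u)}(h',h)\qquad(1\le i\le d+1). \tag{3.6}
$$
Finally,
$$|v|^\sigma v^dh_0=P_0h_0=\sum_{i=1}^{d+1}(-1)^{i-1}(P_ih_i+P_{i-1}h_{i-1}).$$
Apply (3.6) to each term, apply (3.4) to $(h',h)=(h_1,h_0)$, and use Lemma 3.1. ∎

**Proposition 3.3.** *Let $E$ be a closed real subspace of $L_p(\mathcal N)_{sa}$, where $p\ge2$. Let $(T_s)$ be a strongly continuous semigroup of real-linear contractions on $E$. If $p$ is not even, assume also that*
$$
\|(T_sx_1)^2+(T_sx_2)^2\|_{p/2}\le\|x_1^2+x_2^2\|_{p/2}\qquad(x_1,x_2\in E,\ s\in\mathbb G). \tag{S}
$$
*Then $\|m(T)\|\lesssim1$ for every lacunary sum $m$.*

*Proof.* Conditions (H1) and (H2) hold for $\Phi$ on $E$. They also hold for $\Psi_L$ on $E\oplus E$ with the semigroup $T_s\oplus T_s$. The constant $K$ does not depend on $L$.

Let $x\in E$, $z=mx$ and $X=(z,x)$. For $\omega\in\mathcal B_k(1/2)$ put $h_i=m^i\omega z$. Since $\mathcal A$ is commutative,
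$$(h_i,h_{i-1})=m^i\omega X\qquad(1\le i\le d+1).$$
At most $d+1$ applications of Lemma 2.3 show that $m^i\omega\in C_p\mathcal B_k(3/4)$. By Lemma 3.2 with $(v,u)=S_kX$, and by (2.1),
$$Q^\Phi_{S_kz}(\omega z)\lesssim L^{-2}\sup_{\omega'\in\mathcal B_k(3/4)}Q^{\Psi_L}_{S_kX}(\omega'X).$$
Lemma 2.3 also gives $S_kz\to0$. Using both halves of Proposition 2.2 and then (3.2), we obtain
$$
\|z\|_p^p\lesssim\mathcal E^\Phi_{1/2}(z)\lesssim L^{-2}\,\mathcal E^{\Psi_L}_{3/4}(X)\lesssim L^{-2}\,\Psi_L(X)\lesssim L^{-2}\|z\|_p^p+L^{p-2}\|x\|_p^p.
$$
The implied constants are independent of $L$. Choosing $L$ large in terms of $p$ gives $\|z\|_p\lesssim\|x\|_p$. ∎

## 4. Proof of Theorem C

We first check (S) for positive maps. The weighted interpolation below is the device used for data processing inequalities in [Be, HJ].

**Lemma 4.1.** *Let $2<p<\infty$. Every positive contraction $T$ on $L_p(\mathcal M)$ satisfies (S) on $L_p(\mathcal M)_{sa}$.*

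*Proof.* Put $q=p'$ and $\alpha=2-q\in(0,1)$. Then
$$q/\alpha=(p/2)',\qquad \frac{1-\alpha}p+\alpha=\frac1q.$$
By duality and density, it suffices to prove
$$
\sum_{i=1}^2\tau\big(a^\alpha(Tx_i)^2\big)\le\|x_1^2+x_2^2\|_{p/2} \tag{4.1}
$$
when $\|a\|_q<1$ and $a$ is positive and invertible in a corner $f\mathcal Mf$ with $\tau(f)<\infty$.

Fix such an $a$. Approximating $x_1,x_2$ in $L_p$, we may assume that they lie in $e\mathcal Me$ with $\tau(e)<\infty$. Compressing once more by spectral projections of $eT^*(a)e$, we may assume that $eT^*(a)e$ is bounded. Put $b=eT^*(a)e+\epsilon e$, with $\epsilon>0$ so small that $\|b\|_q\le1$. Powers of $a$ and $b$ are taken in their respective corners.

*Step 1.* Consider the analytic family
$$V_\zeta(c)=a^{\zeta/2}\,T\big(b^{-\zeta/2}cb^{-\zeta/2}\big)\,a^{\zeta/2}\qquad(c\in e\mathcal Me).$$
For $\operatorname{Re}\zeta=0$ it is contractive in the $L_p$-norm. The map $V_1$ is positive, and $\tau(V_1c)\le\tau(c)$ for $c\ge0$. Its adjoint is therefore positive and subunital, hence contractive by the Russo–Dye theorem. So $V_\zeta$ is contractive in the $L_1$-norm for $\operatorname{Re}\zeta=1$. Stein interpolation at $\zeta=\alpha$ gives
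$$
\|a^{\alpha/2}T(y)a^{\alpha/2}\|_q\le\|b^{\alpha/2}yb^{\alpha/2}\|_q\qquad(y\in e\mathcal Me). \tag{4.2}
$$

*Step 2.* Let $x\in e\mathcal Me$ be self-adjoint, and let $s\in e\mathcal Me$ be positive and invertible. Suppose first that $s^{-1/2}xs^{-1/2}=\sum\lambda_je_j$ is a finite spectral decomposition with $\sum e_j=e$. With $w_j=T(s^{1/2}e_js^{1/2})\ge0$ we have
$$Ts=\sum w_j,\qquad Tx=\sum\lambda_jw_j,\qquad T(xs^{-1}x)=\sum\lambda_j^2w_j.$$
Thus $T(x)a^{\alpha/2}$ is the product of the row $(w_j^{1/2})_j$ and the column $(\lambda_jw_j^{1/2}a^{\alpha/2})_j$. Hölder's inequality with $\frac12=\frac1{2p}+\frac1{2q}$ gives
$$\|T(x)a^{\alpha/2}\|_2^2\le\|Ts\|_p\,\|a^{\alpha/2}T(xs^{-1}x)a^{\alpha/2}\|_q.$$
Uniform approximation of $s^{-1/2}xs^{-1/2}$ removes the assumption of finite spectrum.

Put $g=xb^\alpha x$. By (4.2) and the identity $\|c^*c\|_q=\|cc^*\|_q$,
$$\tau\big(a^\alpha(Tx)^2\big)\le\|s\|_p\,\|s^{-1/2}gs^{-1/2}\|_q.$$
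For $s=(g+\eta e)^{1/p}$, the right side is at most $\tau(g+\eta e)$. Letting $\eta\to0$ gives $\tau(a^\alpha(Tx)^2)\le\tau(b^\alpha x^2)$. Sum over $x=x_1,x_2$. Since $\|b^\alpha\|_{(p/2)'}\le1$, we obtain (4.1). ∎

*Proof of Theorem C.* Colouring the intervals $[a_i,4b_i]$ greedily from left to right splits them into at most $R$ families of pairwise disjoint intervals. Number one family increasingly by $j=0,\dots,N$. Put $t_j=4b_j$ for $j\le N$, and $t_{j+1}=4t_j$ for $j\geq N$. For $1\le j\le N$ we have $t_{j-1}<a_j\le t_j/4$. So the sum $m$ of the atoms in this family is a lacunary sum. It remains to show that $\|m(T)\|\lesssim1$.

Conditions (a)–(d) pass to adjoints, and the adjoint semigroup is strongly continuous by reflexivity. In these four cases we may therefore assume $p\ge2$.

*Case (b).* Apply Proposition 3.3 with $E=L_p(\mathcal M)_{sa}$, using Lemma 4.1 if $p>2$. Then split a general element into real and imaginary parts.

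*Cases (a), (c), (d).* Let $E\subset L_p(\mathbb M_2\otimes\mathcal M)_{sa}$ consist of the matrices
$$\hat x=\begin{pmatrix}0&x\\x^*&0\end{pmatrix},\qquad x\in L_p(\mathcal M),$$
with the semigroup $\hat x\mapsto\widehat{T_sx}$. Since $\|\hat x\|_p^p=2\|x\|_p^p$, Proposition 3.3 settles (d). For (a) and (c) we check (S). With matrix units $e_{ij}$,
$$\|\hat x_1^2+\hat x_2^2\|_{p/2}^{p/2}=\|e_{11}\otimes x_1+e_{12}\otimes x_2\|_p^p+\|e_{11}\otimes x_1+e_{21}\otimes x_2\|_p^p.$$
This gives (S) in case (c). In case (a) the right side equals
$$2\big\|(|x_1|^2+|x_2|^2)^{1/2}\big\|_p^p=c_p\,\mathbb E\|g_1x_1+g_2x_2\|_p^p,$$
where $g_1,g_2$ are independent standard complex Gaussians. So (S) holds for every contraction. This is the Marcinkiewicz–Zygmund argument.

*Case (e).* By interpolation, the semigroup is contractive and strongly continuous on every $L_r(\mathcal M)$, $1<r<\infty$. Let $r$ be the least even integer with $r\ge\max(p,p')$. Apply case (d) on $L_r$ and on $L_{r'}$, and interpolate. ∎

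## 5. Proof of Theorem A

Take $\mathbb G=\{0,1,2,\dots\}$ and $T_s=T^s$. This semigroup is admissible. Put
$$N_i=n_i+1,\qquad\kappa_i=U_{N_{i+1}}-U_{N_i},\qquad\eta_i=1-N_i/N_{i+1}\in(0,1).$$
Then $\kappa_i(T)=M_{n_{i+1}}(T)-M_{n_i}(T)$, and
$$\|\kappa_i\|=2\eta_i,\qquad\|(1-\delta_s)\kappa_i\|\le4s/N_i.$$
For $l\ge0$ let $\Lambda_l=\{i:2^{-l-1}<\eta_i\le2^{-l}\}$. If $i\in\Lambda_l$, then $\pm2^{l-2}\kappa_i$ is a $(2^{-l}N_i,N_{i+1})$-atom.

List $\Lambda_l$ in increasing order, and split it into $2^l$ classes according to rank modulo $2^l$. Each $j\in\Lambda_l$ satisfies $\log(N_{j+1}/N_j)\ge\eta_j>2^{-l-1}$. Hence $\log(N_{i'}/N_i)\ge\frac12$ whenever $i<i'$ belong to the same class.

Fix a class $\Gamma$ and a point $t>0$. If $t\in[2^{-l}N_i,4N_{i+1}]$, then either $N_i\in[t/4,2^lt]$ or $N_i<t/4\le N_{i+1}$. The first alternative holds for at most $2l+4$ indices $i\in\Gamma$, and the second for at most one. Theorem C therefore gives, for every choice of signs,
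$$\Big\|\sum_{i\in\Gamma}\pm\kappa_i(T)\Big\|\lesssim(l+1)2^{-l}.$$

The space $L_p(\mathcal M)$ has type $r=\min(p,2)>1$. Inserting an additional independent random sign for each of the $2^l$ classes, we get
$$\mathbb E\Big\|\sum_{i\in\Lambda_l}\varepsilon_i\kappa_i(T)x\Big\|_p\lesssim2^{l/r}(l+1)2^{-l}\|x\|_p.$$
The right side is summable in $l$. Thus $\mathbb E\|\sum_i\varepsilon_i\kappa_i(T)x\|_p\lesssim\|x\|_p$, which is (1.1) by the noncommutative Khintchine inequality. ∎

With $\mathbb G=[0,\infty)$, the same proof applies to the averages $\frac1t\int_0^tT_s\,ds$ of an admissible $C_0$-semigroup.

**Remark 5.1.** The shift $(Vf)(k)=f(k+1)$ on $\ell_p(\mathbb Z;L_p(\mathcal M))$ is a positive contraction on a noncommutative $L_p$-space, so it is admissible. Suppose that $B^{-1}\|x\|_p\le\|T^kx\|_p\le B\|x\|_p$ for all $k\ge0$ and all $x$. Let $\kappa$ be supported in $[0,b]$, and put $f(k)=1_{[0,n+b]}(k)T^kx$. Then $(\kappa(V)f)(k)=T^k\kappa(T)x$ for $0\le k\le n$. Letting $n\to\infty$ gives the usual transference bound $\|\kappa(T)\|\le B^2\|\kappa(V)\|$.

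So Theorems C and A hold for such $T$, with an extra factor $B^2$. This recovers (1.1) for invertible power bounded operators and for isometries. The Lamperti class then follows by the dilation argument of [HLX].

## 6. Proof of Theorem B

Let $f\in H_0^\infty(\Sigma_\theta)$ with $\sup|f|\le1$. At the cost of a factor $2$, we may assume that $f(\bar z)=\overline{f(z)}$. Let $\phi=\frac12(\theta+\frac\pi2)$, and orient $\partial\Sigma_\phi$ upwards. Define the real-valued function
$$G(s)=\frac1{2\pi i}\int_{\partial\Sigma_\phi}e^{sz}f(z)\,\frac{dz}z\qquad(s>0).$$
For $\operatorname{Re}z<0$ we have $\int_0^\infty e^{sz}T_s\,ds=(A-z)^{-1}$. Fubini's theorem therefore gives $G'\in L_1(0,\infty)$ and
$$f(A)x=\int_0^\infty G'(s)\,T_sx\,ds.$$
By dominated convergence and Cauchy's theorem, $G(s)\to0$ as $s\to0$ and as $s\to\infty$. Replace the part of the contour inside $|z|<1/s$ by the arc $|z|=1/s$, $|\arg z|\le\phi$. Estimating the resulting integrals gives
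$$|s^jG^{(j)}(s)|\le C_\theta\qquad(j=0,1,2).$$

Choose a real $\chi\in C_c^\infty(\frac12,2)$ with $\sum_{k\in\mathbb Z}\chi(2^{-k}s)=1$ for $s>0$. Let $\kappa_k$ be the measure with density $\frac{d}{ds}\big(G(s)\chi(2^{-k}s)\big)$. This density has integral zero and $L_1$-norm $O_\theta(1)$, and its derivative has $L_1$-norm $O_\theta(2^{-k})$. So $\kappa_k$ is a constant $C'_\theta$ times a $(2^k,2^{k+1})$-atom.

The intervals $[2^k,2^{k+3}]$ overlap at most four times. By Theorem C,
$$\Big\|\sum_{|k|\le n}\kappa_k(T)\Big\|\le C_{p,\theta}\qquad(n\ge0).$$
Since $G'\in L_1$ and $G$ vanishes at $0$ and at $\infty$, the densities of $\sum_{|k|\le n}\kappa_k$ converge to $G'$ in $L_1$. Hence $\|f(A)\|\le C_{p,\theta}$. ∎
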